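\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\ord}{\operatorname{ord}}

\title[An algebraic criterion for Lipschitz normal embedding]{An algebraic criterion for Lipschitz normal embedding of complex analytic germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a reduced complex hypersurface germ of any dimension is Lipschitz normally embedded if and only if two explicit ideals, built from the derivatives of its equation, have the same integral closure. For an isolated singularity this is an equality of two multiplicities. The proof uses a connectedness criterion that holds in any codimension. From that criterion we deduce that minimal singularities of every dimension, and Schubert varieties in Grassmannians, are Lipschitz normally embedded. We also show that Moderately Discontinuous homology fails to detect Lipschitz normal embedding for the surface $xz^2=y^3+x^4$. This answers a question of Fern\'andez de Bobadilla et al.\ in the isolated and in the complex analytic case.
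\end{abstract}

\maketitle

\section{Introduction}

A connected subanalytic set $X\subset\R^n$ carries the \emph{outer metric} $d_{out}(p,q)=\|p-q\|$ and the \emph{inner metric} $d_{inn}(p,q)$, the infimum of the lengths of the paths in $X$ from $p$ to $q$. Following Birbrair and Mostowski \cite{BMo}, $X$ is called \emph{Lipschitz normally embedded} (\emph{LNE}) if $d_{inn}\le C\,d_{out}$ for some constant $C$. A germ $(X,0)$ is LNE if such an inequality holds near $0$.

Two general characterizations are known. The link criterion of Mendes and Sampaio \cite{MS}, extended to all o-minimal structures by Nguyen \cite{Ng}, reduces the property to a uniform estimate on the links. The other is the arc criterion.

\begin{thm}[\cite{BMe}]\label{thm_arc}
A closed subanalytic germ $(X,0)$ is LNE if and only if, for any two subanalytic arcs $\gamma,\delta$ in $X$ parametrized by the distance to $0$, the inner and outer distances between $\gamma(t)$ and $\delta(t)$ have the same order in $t$.
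\end{thm}

The order of the inner distance is a rational number by \cite{KO}. Both criteria require control of the inner metric. For a complex analytic germ, however, being LNE depends only on the local ring, and one would like to decide it from the equations. A curve is LNE exactly when its branches are smooth with distinct tangents. For normal surfaces, Neumann, Pedersen and Pichon \cite{NPP1} gave a criterion in terms of test curves for generic projections. It led to the results of \cite{MP,BFP} and to the following theorem.

\begin{thm}[\cite{NPP2}]\label{thm_NPP}
A rational surface singularity is LNE if and only if it is minimal.
\end{thm}

In higher dimension there are necessary conditions \cite{FS,DT} and results on particular families \cite{KKKL,KPR,NOPS}, but to our knowledge no algebraic characterization. See \cite{FP} for a survey. In this paper we give one for hypersurfaces of any dimension, with arbitrary singular locus.

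Let $(X,0)\subset(\C^n,0)$ be a reduced analytic germ. A \emph{test} is a pair $(\gamma,r)$, where $\gamma:(\C,0)\to(X,0)$ is a holomorphic arc, possibly constant, and $r$ is a positive integer. If $X=\{f=0\}$ with $f$ reduced, we write
\begin{equation}\label{eq_F}
f(\gamma(t)+t^rw)=t^\nu F(w,t),\qquad F(w,0)\not\equiv0,
\end{equation}
and call $\ini_{\gamma,r}f:=F(w,0)\in\C[w_1,\dots,w_n]$ the \emph{initial polynomial} of the test.

Let $m\ge2$ be the multiplicity of $f$. Consider the following ideals of $\cO_{X,0}$:
\[
J_k=\big(\partial^\mu f:\ |\mu|=k\big),\qquad
K_k=\big(\partial_if\cdot\partial_j\partial^\mu f-\partial_jf\cdot\partial_i\partial^\mu f:\ i<j,\ |\mu|=k-1\big).
\]
Let $|J_k|$ and $|K_k|$ denote the maximum of the moduli of the displayed generators. On the regular part $X_{reg}=X\cap\{df\ne0\}$ set
\[
\alpha_f=\max_{2\le k\le m}\Big(\frac{|J_k|}{|J_1|}\Big)^{\frac1{k-1}},\qquad
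\beta_f=\max_{2\le k\le m}\Big(\frac{|K_k|}{|J_1|^2}\Big)^{\frac1{k-1}}.
\]
The function $\alpha_f$ is a truncated version of Smale's invariant $\gamma$ from the theory of Newton's method \cite{Sm}. The function $\beta_f$ only sees the derivatives that involve at least one direction tangent to $X$. Finally, with $M=(m-1)!$ and $e_k=M/(k-1)$, put
\[
\mathfrak a=\sum_{k=2}^mJ_k^{\,e_k}J_1^{\,2M-e_k},\qquad
\mathfrak b=\sum_{k=2}^mK_k^{\,e_k}J_1^{\,2M-2e_k}.
\]
Since $K_k\subset J_1J_k$, we have $\mathfrak b\subset\mathfrak a$.

\begin{thm}[Main Theorem]\label{thm_main}
Let $f:(\C^n,0)\to(\C,0)$ be a reduced holomorphic germ of multiplicity $m\ge2$, and let $X=\{f=0\}$. The following statements are equivalent.

(i) $(X,0)$ is LNE.

(ii) The polynomial $\ini_{\gamma,r}f$ is squarefree for every test $(\gamma,r)$.

(iii) There is $C>0$ such that $\alpha_f\le C\beta_f$ on $X_{reg}$ near $0$.

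(iv) The ideals $\mathfrak a$ and $\mathfrak b$ have the same integral closure in $\cO_{X,0}$.

\noindent If the singularity is isolated, they are also equivalent to:

(v) $\mathfrak b$ has finite colength and the Hilbert--Samuel multiplicities $e(\mathfrak a)$, $e(\mathfrak b)$ are equal.
\end{thm}

For the constant arc, (ii) says that the tangent cone is reduced, which is the necessary condition of Fernandes and Sampaio \cite{FS}. So their condition becomes sufficient when the centre of the rescaling is allowed to move. Conditions (iv) and (v) involve no arcs and no generic choices.

The theorem rests on a criterion valid in any codimension. For a test $(\gamma,r)$, let $\cX_{\gamma,r}$ be the germ at $(0,0)\in\C^n\times\C$ of the closure of
\[
\{(w,t):\ t\ne0,\ \gamma(t)+t^rw\in X\},
\]
with its reduced structure. Let $X_{\gamma,r}\subset\cX_{\gamma,r}$ be the subspace, possibly non-reduced, defined by the ideal $(t)$.

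\begin{thm}\label{thm_conn}
A reduced complex analytic germ $(X,0)$ is LNE if and only if the germ $\cX_{\gamma,r}\setminus\{t=0\}$ is connected for every test. In particular, $(X,0)$ is LNE if every $X_{\gamma,r}$ is reduced.
\end{thm}

We give two applications in higher codimension. A reduced Cohen--Macaulay germ has \emph{minimal multiplicity} if $\operatorname{mult}=\operatorname{edim}-\dim+1$. It is a \emph{minimal singularity} in the sense of Koll\'ar \cite{Ko} if moreover its tangent cone is reduced.

\begin{thm}\label{thm_min}
A reduced Cohen--Macaulay germ of minimal multiplicity, of any dimension, is LNE if and only if it is a minimal singularity.
\end{thm}

Rational surface singularities have minimal multiplicity, so this contains Theorem \ref{thm_NPP}. Our proof does not use resolution graphs.

A flag variety $G/P$ is \emph{cominuscule} if the unipotent radical of $P$ is abelian. Examples are Grassmannians, Lagrangian Grassmannians, quadrics, and products of these. An irreducible subvariety is \emph{multiplicity-free} if its class is a sum of distinct Schubert classes.

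\begin{thm}\label{thm_sch}
A multiplicity-free subvariety of a cominuscule flag variety is LNE at each of its points. In particular this holds for all Schubert varieties in Grassmannians.
\end{thm}

Generic determinantal varieties are open subsets of such Schubert varieties. For them the result is due to \cite{KKKL,KPR}.

Fern\'andez de Bobadilla, Heinze, Pe Pereira and Sampaio \cite{BHPS} asked whether LNE germs can be recognized by comparing their inner and outer Moderately Discontinuous homologies (MD-homologies). Nguyen \cite{Ng} found a real counterexample with non-isolated singularities. The question remained open for isolated singularities and for complex analytic germs \cite{Ng,FP}. One example settles both cases.

\begin{thm}\label{thm_MD}
The surface $X=\{xz^2=y^3+x^4\}\subset\C^3$ has an isolated singularity at $0$ and is not LNE there. Nevertheless, for every $p\in X$, every $b\in(0,\infty]$ and every abelian group $A$, the identity induces an isomorphism
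\[
MDH^b_\bullet((X,p,d_{inn}),A)\longrightarrow MDH^b_\bullet((X,p,d_{out}),A).
\]
\end{thm}

Theorems \ref{thm_main} and \ref{thm_conn} are proved in Section \ref{section2}, Theorems \ref{thm_min} and \ref{thm_sch} in Section \ref{section3}, and Theorem \ref{thm_MD} in Section \ref{section4}.

We use Curve Selection and the local conic structure of subanalytic sets without comment. For non-negative functions, $u\lesssim v$ means $u\le Cv$ for some constant $C$, and $u\sim v$ means $u\lesssim v\lesssim u$. The inner metric of $X$ is also written $d_X$, and $B(p,\rho)$ is an open Euclidean ball. Replacing $t$ by $t^N$ turns a test $(\gamma,r)$ into the test $(\gamma(t^N),Nr)$, which has the same initial polynomial.

\section{Proof of the main theorem}\label{section2}

The idea is the following. If two arcs are much closer for the outer metric than for the inner one, we rescale $X$ at an intermediate rate. The rescaled family falls into two pieces that meet only in the limit, and this produces a nilpotent function on the limit. For a hypersurface the limit then has a multiple component. Rescaling again at a general point of that component produces several parallel hyperplanes, and this is the configuration that $\beta_f/\alpha_f$ detects.

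An irreducible germ stays connected when a proper analytic subset is removed. Hence $\cX_{\gamma,r}\setminus\{t=0\}$ is disconnected if and only if
\[
\cX_{\gamma,r}=\cX'\cup\cX'',\qquad \cX'\cap\cX''\subset\{t=0\},
\]
where $\cX'$ and $\cX''$ are non-empty unions of irreducible components. We then say that the test \emph{splits}. We always choose the notation so that the line $\{w=0\}$ lies in $\cX'$.

\begin{lem}\label{lem_split}
If $(\gamma,r)$ splits, there is $\varepsilon>0$ such that
\[
d_X\big(\gamma(t),\gamma(t)+t^rw\big)\ge\varepsilon|t|^r
\]
for all $(w,t)\in\cX''$ near the origin with $t\neq0$. In particular, $(X,0)$ is not LNE.
\end{lem}

\begin{proof}
Choose $\varepsilon$ so that the decomposition holds on $\{\|w\|<\varepsilon,\ |t|<\varepsilon\}$. A path in $X$ of length less than $\varepsilon|t|^r$ between the two points would rescale to a path from $(0,t)\in\cX'$ to $(w,t)\in\cX''$. That path would lie in this neighbourhood and avoid $\{t=0\}$, which is impossible. The outer distance between the two points is $|t|^r\|w\|$, and $w$ can be taken arbitrarily small.
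\end{proof}

\begin{lem}\label{lem_exists}
If $(X,0)$ is not LNE, then some test splits.
\end{lem}

\begin{proof}
By Theorem \ref{thm_arc} and Puiseux's theorem, there are real analytic arcs $\gamma,\delta$ in $X$ through $0$ such that, for $t>0$,
\[
d_X(\gamma(t),\delta(t))\sim t^l,\qquad \|\gamma(t)-\delta(t)\|\sim t^k,\qquad 0<l<k.
\]
After replacing $t$ by a power, there is an integer $r$ with $l<r<k$. The power series $\gamma,\delta$ define holomorphic arcs, and these still lie in $X$. So $(\gamma,r)$ is a test. Put $\sigma(t)=t^{-r}(\delta(t)-\gamma(t))$. The point $(\sigma(t),t)$ lies in $\cX_{\gamma,r}$ and tends to the origin.

By the Milnor--L\^e fibration theorem \cite{Le}, for $0<\eta\ll\varepsilon\ll1$ the function $t$ is a locally trivial fibration on
\[
E=\cX_{\gamma,r}\cap\overline{B(0,\varepsilon)}\cap\{0<|t|<\eta\}.
\]
In each fibre take the connected component containing $(0,t)$, and let $E'$ be the union of these components. Since $t\mapsto(0,t)$ is a continuous section, $E'$ is open and closed in $E$.

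The fibres form a bounded subanalytic family of compact sets. By \cite[Proposition 1.4]{KP}, each is the union of a bounded number of closed sets that are LNE with a uniform constant. So their connected components have uniformly bounded inner diameter. If $(\sigma(t),t)\in E'$, this gives $d_X(\gamma(t),\delta(t))\lesssim t^r$, which is false for small $t>0$. Thus both $E'$ and $E\setminus E'$ accumulate at the origin, and the test splits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_conn}]
The equivalence follows from Lemmas \ref{lem_split} and \ref{lem_exists}. The last assertion is the classical argument for extending idempotents across a reduced fibre. Suppose that a test splits and that $X_{\gamma,r}$ is reduced. By the Nullstellensatz, $t^k=g'+g''$ on $\cX_{\gamma,r}$, where $g'$ vanishes on $\cX'$ and $g''$ vanishes on $\cX''$. Take $k$ minimal. Evaluating at the origin shows that $k\ge1$. Since $g'g''=0$, we have $g'^2=t^kg'\in(t)$, and therefore $g'=th'$. In the same way $g''=th''$. No component of $\cX_{\gamma,r}$ lies in $\{t=0\}$. Hence $h'$ vanishes on $\cX'$, $h''$ vanishes on $\cX''$, and $t^{k-1}=h'+h''$. This contradicts the choice of $k$.
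\end{proof}

For the rest of this section $X=\{f=0\}$ is as in Theorem \ref{thm_main}. The function $F$ in \eqref{eq_F} is holomorphic near $\C^n\times\{0\}$. It is not divisible by $t$, and it is reduced where $t\ne0$. So $F$ is a reduced equation of $\cX_{\gamma,r}$, and $X_{\gamma,r}$ is the germ defined by $\ini_{\gamma,r}f$. Moreover,
\begin{equation}\label{eq_scale}
\partial_w^\mu F(0,t)=t^{|\mu|r-\nu}(\partial^\mu f)(\gamma(t)).
\end{equation}
Some derivative of $f$ of order $m$ is a unit. Hence $\nu\le mr$ and $\deg\ini_{\gamma,r}f\le m$.

We call a test \emph{parallel} if its initial polynomial is $P(\ell(w))$, where $\ell$ is a non-zero linear form and $P$ is a polynomial of degree at least $2$ with a simple root at $0$.

\begin{lem}\label{lem_par}
Condition (iii) of Theorem \ref{thm_main} fails if and only if there is a parallel test.
\end{lem}

\begin{proof}
Consider a test whose initial polynomial $g=g_1+\dots+g_m$, with $g_k$ homogeneous of degree $k$, has $g_1\ne0$. Define $\alpha_g,\beta_g$ by the same formulas as for $f$, with the same $m$. By \eqref{eq_scale}, $\gamma(t)\in X_{reg}$ for small $t\ne0$, and
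\begin{equation}\label{eq_lim}
|t|^r\alpha_f(\gamma(t))\to\alpha_g(0),\qquad |t|^r\beta_f(\gamma(t))\to\beta_g(0).
\end{equation}
We have $\alpha_g(0)>0$ exactly when $\deg g\ge2$. We have $\beta_g(0)=0$ exactly when all the linear forms $\partial^\mu g_k$ with $|\mu|=k-1$ are proportional to $g_1$. This means that $\partial_vg_k=0$ for all $k$ and all $v\in\ker g_1$, that is, $g\in\C[g_1]$. Therefore such a test is parallel if and only if $\beta_f/\alpha_f\to0$ along $\gamma$. In particular, a parallel test violates (iii).

Conversely, suppose that (iii) fails. Curve Selection gives a real analytic arc $\gamma$ through $0$, contained in $X_{reg}$ for $t>0$, along which $\beta_f/\alpha_f\to0$. Regard it as a holomorphic arc, and let $v_k$ be the order of $J_k$ along it. Then $0<v_1<\infty$ and $v_m=0$, so
\[
r=\max_{2\le k\le m}\frac{v_1-v_k}{k-1}>0.
\]
After replacing $t$ by a power, $r$ is an integer. We have $v_k+kr\ge v_1+r$ for $k\le m$, and also for $k>m$ because $mr\geq v_1+r$. So $\ini_{\gamma,r}f$ has a non-zero linear part. By the first paragraph, the test is parallel.
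\end{proof}

\begin{lem}\label{lem_mult}
If some initial polynomial is not squarefree, then there is a parallel test.
\end{lem}

\begin{proof}
Suppose that $\ini_{\gamma,r}f$ has an irreducible factor of multiplicity $e\ge2$. Let $w_0\in\C^n$ be a general zero of this factor. There are local coordinates $(y,z)\in\C^{n-1}\times\C$ centred at $w_0$ in which $\ini_{\gamma,r}f$ is a unit times $z^e$. By Weierstrass preparation, $F$ is a unit times a polynomial $Q(y,z,t)$, monic of degree $e$ in $z$, with $Q(y,z,0)=z^e$.

Since $F$ is reduced, the discriminant of $Q$ is $t^N\Delta(y,t)$ with $\Delta(y,0)\not\equiv0$. Moving $w_0$ along $\{z=0\}$, we may assume that $\Delta$ is a unit. Then $\{Q=0\}$ is an unramified covering of the product of a polydisc and a punctured disc. After replacing $t$ by a power, this covering is trivial, and Riemann's extension theorem gives
\[
Q=\prod_{j=1}^e\phi_j,\qquad \phi_j=z-z_j(y,t).
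\]
Here $z_j$ is holomorphic, $z_j(y,0)=0$, and the series $z_j(0,t)$ are distinct.

Let $w_1(t)$ be the point with coordinates $(0,z_1(0,t))$, and put
\[
q=\max_{j\ge2}\ \ord_t\big(z_1(0,t)-z_j(0,t)\big)\ge1.
\]
Regard $\phi_j$ as a function of $(w,t)$. Since $\phi_j(w,0)=z$, the differential of $\phi_j$ with respect to $w$ at $(w_0,0)$ is a non-zero linear form $\ell$ independent of $j$. Thus, locally uniformly in $w$,
\[
\phi_j\big(w_1(t)+t^qw,t\big)=z_1(0,t)-z_j(0,t)+t^q\big(\ell(w)+O(t)\big).
\]
The leading coefficient in $t$ is $\ell(w)$ for $j=1$. It is $\ell(w)+c_j$, with $c_j\ne0$, for the indices $j$ that attain the maximum $q$. It is a non-zero constant for the other indices. So the test $(\gamma+t^rw_1,\ r+q)$ has initial polynomial $c\,\ell\prod_j(\ell+c_j)$, with $c\neq0$ and a non-empty product. This test is parallel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
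The implication (ii) $\Rightarrow$ (i) follows from Theorem \ref{thm_conn}, and (iii) $\Rightarrow$ (ii) follows from Lemmas \ref{lem_par} and \ref{lem_mult}.

We prove (i) $\Rightarrow$ (iii). Suppose that $X$ is LNE and that (iii) fails. By Lemma \ref{lem_par} there is a parallel test, with initial polynomial $P(\ell)$. The polynomial $P$ has a root $c\ne0$. Choose $w_0$ with $\ell(w_0)=c$. By Hurwitz's theorem on the line $\C w_0$, there are points $w(t)\to w_0$ with $F(w(t),t)=0$. Since $X$ is LNE, $0$ and $w(t)$ are joined in $\{F(\cdot,t)=0\}$ by paths of bounded length. These paths stay in a compact set, so $P(\ell)$ tends to $0$ uniformly on them. Hence $\ell$ maps them into arbitrarily small neighbourhoods of the finite set $P^{-1}(0)$. This is impossible, because along each path $\ell$ goes from $0$ to a value close to $c$.

We prove (iii) $\Leftrightarrow$ (iv). On the dense subset $X_{reg}$ we have
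\[
|\mathfrak a|\sim|J_1|^{2M}\alpha_f^M,\qquad |\mathfrak b|\sim|J_1|^{2M}\beta_f^M.
\]
So (iii) says that $|\mathfrak a|\lesssim|\mathfrak b|$ on $X$ near $0$. By \cite{LT}, this holds if and only if $\mathfrak a$ is contained in the integral closure of $\mathfrak b$. As $\mathfrak b\subset\mathfrak a$, this is (iv).

Finally, suppose that the singularity is isolated. Since $J_m$ is the unit ideal, $\mathfrak a$ lies between $J_1$ and a power of $J_1$, so it is primary to the maximal ideal. The ring $\cO_{X,0}$ is formally equidimensional, and (iv) $\Leftrightarrow$ (v) is Rees's theorem \cite{Re}.
\end{proof}

\begin{example}
(1) Let $f\neq0$ be a polynomial of degree at most one in each variable. The same is then true of every initial polynomial, which is therefore squarefree. So $\{f=0\}$ is LNE at every point. This covers determinants, Pfaffians, permanents and the basis generating polynomials of matroids.

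(2) The germ $x_1^{a_1}+\dots+x_n^{a_n}=0$, with $2\le a_1\le\dots\le a_n$, is LNE if and only if $a_1=a_2$. Necessity follows from the constant arc. Conversely, let $a_1=a_2$. An initial polynomial has the form $\sum P_i(w_i)$ with $P_i(0)=0$. If some $P_i$ has degree at least $2$, then $\ord\gamma_i\ge r$ and $\nu=a_ir$. As $\nu\le a_1r$, we get $\nu=a_1r=a_2r$, so $P_1$ and $P_2$ are both non-zero. The critical locus of $\sum P_i$ then has codimension at least $2$. In all cases the polynomial is squarefree.
\end{example}

\begin{rem}
In higher codimension, an LNE germ may have a non-reduced $X_{\gamma,r}$. The curve with branches $(t,0,0)$, $(0,t,0)$, $(t,t,0)$, $(t,-t,t^2)$ is LNE. It has embedding dimension $3$ and coplanar tangents, so its tangent cone is not reduced at the vertex.
\end{rem}

\section{Applications}\label{section3}

\subsection{Minimal singularities}
We first show that it is enough to estimate the inner metric along generic families of parallel curve sections.

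\begin{lem}\label{lem_slice}
Let $(X,0)\subset(\C^n,0)$ have pure dimension $d\ge1$. Suppose that for a generic linear map $\pi:\C^n\to\C^{d-1}$ we have $d_X(p,q)\lesssim\|p-q\|$ for all $p,q\in X$ near $0$ with $\pi(p)=\pi(q)$. The constant and the neighbourhood may depend on $\pi$. Then $(X,0)$ is LNE.
\end{lem}

\begin{proof}
Otherwise some test splits. The germ $\cX''$ has dimension $d+1$, and $\cX''\cap\{t=0\}$ has dimension $d$. For generic $\pi$ the latter meets $\{\pi(w)=0\}$ in dimension $1$, while $\cX''\cap\{\pi(w)=0\}$ has dimension at least $2$. So there are points $(w,t)\in\cX''$, arbitrarily close to the origin, with $t\ne0$ and $\pi(w)=0$. The points $\gamma(t)$ and $\gamma(t)+t^rw$ lie in the same fibre of $\pi$, and Lemma \ref{lem_split} contradicts the hypothesis.
\end{proof}

The curves that arise are the following. What matters is that their LNE constant is uniform; the LNE property of a single affine curve is characterized in \cite{CGM}.

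\begin{lem}\label{lem_curve}
Let $\overline\Gamma\subset\PP^m$ be a reduced connected curve. Suppose that it meets the hyperplane at infinity transversally, exactly at the points $\infty_1,\dots,\infty_m$ of the coordinate axes. Then $\Gamma=\overline\Gamma\cap\C^m$ is LNE with a constant depending only on $m$.
\end{lem}

\begin{proof}
At $\infty_j$ the function $1/x_j$ is a local parameter, and $x_i/x_j$ vanishes for $i\ne j$. Thus $x_i$ has a single pole on $\overline\Gamma$, namely a simple pole at $\infty_i$. So $x_i$ maps the irreducible component containing $\infty_i$ isomorphically onto $\PP^1$, and it is constant on the other components. Every component contains some $\infty_i$, and distinct components meet only in $\C^m$.

Let $p\ne q$ be points of $\Gamma$ on one component $Z$. Choose an isomorphism $\tau:Z\to\PP^1$ with $\tau(p)=0$ and $\tau(q)=\infty$. If $\infty_i\in Z$, put $\tau_i=\tau(\infty_i)\in\C^*$. Then
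\[
x_i=x_i(p)+\big(x_i(q)-x_i(p)\big)\frac{\tau}{\tau-\tau_i}.
\]
Some ray from $0$ to $\infty$ makes an angle at least $\pi/m$ with every $\tau_i$. It defines a path from $p$ to $q$ in $\Gamma$ along which
\[
\int|dx_i|\le c_m|x_i(q)-x_i(p)|,\qquad c_m=\int_0^\infty\frac{d\rho}{\rho^2-2\rho\cos(\pi/m)+1}<\infty .
\]

Now let $p,q\in\Gamma$ be arbitrary. Join them through a chain of distinct components, and use such a path on each component. Each coordinate varies on at most one of these paths. The total length is therefore at most $c_m\sum_i|x_i(q)-x_i(p)|$.
\end{proof}

Let $L\subset\C^m$, $m\geq 2$, be the union of the coordinate axes, with ideal $I=(x_ix_j:i\ne j)$. Its deformation theory is well known (see \cite{St}). We include the part that we need.

\begin{lem}\label{lem_versal}
The germ $(L,0)$ has a versal deformation given by a flat algebraic family of curves $\Gamma_s\subset\C^m$, $s\in S$, all of which satisfy the hypothesis of Lemma \ref{lem_curve}.
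\end{lem}

\begin{proof}
We check that $T^1_L$ is concentrated in negative degrees. Let $\psi:I\to\C[x]/I$ be a homomorphism of degree $k\ge0$, and write $\psi(x_ix_j)=\sum_lc_{ij}^lx_l^{k+2}$. For $l\notin\{i,j\}$, the relation $x_l\psi(x_ix_j)=x_j\psi(x_ix_l)$ gives $c_{ij}^l=0$. So $\psi$ is induced by the vector field $\sum_{i\ne j}c_{ij}^ix_i^{k+1}\partial_j$, and its class in $T^1_L$ is zero.

By Pinkham \cite{Pi}, the formal versal deformation can be chosen $\C^*$-equivariant, with the $x_i$ of weight one and all parameters of positive weight. Its equations are then polynomials, and they define a flat family $\Gamma_s$ with $\lambda\Gamma_s=\Gamma_{\lambda\cdot s}$. A convergent deformation of an isolated singularity that is formally versal is versal \cite[Section II.1.3]{GLS}.

By flatness, $\lambda\Gamma_s$ tends to $L$ as $\lambda\to0$. This means that the leading forms of the ideal of $\Gamma_s$ generate $I$. So in the homogeneous coordinate ring of $\overline\Gamma_s\subset\PP^m$, the homogenizing variable is a non-zero-divisor with quotient $\C[x]/I$. That ring is therefore reduced and Cohen--Macaulay of dimension $2$. Hence $\overline\Gamma_s$ is a reduced connected curve, and its scheme-theoretic intersection with the hyperplane at infinity consists of the $m$ reduced points $\infty_i$.
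\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_min}]
Let $X$ have dimension $d$ and multiplicity $m$. We may assume $m\ge2$. Embed $X$ in $\C^n$ with $n=m+d-1$. By Sally \cite{Sa}, the tangent cone $T$ is Cohen--Macaulay. If $X$ is LNE, then $T$ is generically reduced by \cite{FS}. Hence $T$ is reduced and $X$ is minimal.

Conversely, let $X$ be minimal and let $\pi:\C^n\to\C^{d-1}$ be generic. The scheme $T\cap\ker\pi$ is Cohen--Macaulay, and it is generically reduced by Bertini's theorem. So it is a reduced union of $m$ lines. Its ideal in $\ker\pi\cong\C^m$ contains no linear form, so the lines are linearly independent. The components of $\pi$ form a regular sequence on $T$. Therefore $T\cap\ker\pi$ is the tangent cone of the curve $X\cap\ker\pi$. This curve is thus reduced and has $m$ smooth branches with independent tangents, so it is isomorphic to $(L,0)$.

Since $X$ is Cohen--Macaulay, $\pi|_X$ is flat, that is, it is a deformation of $(L,0)$. By Lemma \ref{lem_versal}, there are a holomorphic germ $u\mapsto s(u)$ and an isomorphism of germs over $\C^{d-1}$
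\[
X\cong\{(x,u)\in\C^m\times\C^{d-1}:\ x\in\Gamma_{s(u)}\}.
\]
An analytic isomorphism changes distances and lengths by bounded factors. So Lemma \ref{lem_curve} gives the hypothesis of Lemma \ref{lem_slice}, and $X$ is LNE.
\end{proof}

\subsection{Schubert varieties}
We use the following result of Brion \cite[Theorem 1]{Br}: a multiplicity-free subvariety $V$ of $G/P$ has a flat degeneration in $G/P$ to a reduced Cohen--Macaulay union $Z$ of Schubert varieties. Necessarily, $Z$ is the union of the Schubert varieties whose classes occur in $[V]$.

\begin{proof}[Proof of Theorem \ref{thm_sch}]
Since $G/P$ is cominuscule, every point is the origin of an open cell $\C^n\subset G/P$ whose translations and homotheties are induced by $G$. Fix a point of $V$ and such a cell, and let $(\gamma,r)$ be a test for $(V,0)$. The maps $x\mapsto t^{-r}(x-\gamma(t))$ extend to automorphisms $g_t$ of $G/P$, meromorphic in $t$. Let $V_0$ be the limit of $g_tV$ in the Hilbert scheme as $t\to0$. By flatness, the germ of $V_0$ at the origin is $V_{\gamma,r}$. By Theorem \ref{thm_conn}, it suffices to show that $V_0$ is reduced.

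Let $B$ be the Borel subgroup defining the Schubert varieties. By Borel's fixed point theorem, the closure of the $B$-orbit of $V_0$ in the Hilbert scheme contains a $B$-stable subscheme $V_1$. The irreducible components of $V_1$ are Schubert varieties, and its class is $[V]$. So $V_1$ contains $Z$. Both have the Hilbert polynomial of $V$, hence $V_1=Z$. Reducedness is an open condition on the Hilbert scheme. So some $B$-translate of $V_0$ is reduced, and therefore $V_0$ is reduced.
\end{proof}

\section{Application to MD-homology}\label{section4}

We refer to \cite{BHPS} for the definition of the groups $MDH^b_\bullet$, $b\in(0,\infty]$. They are functorial for Lipschitz subanalytic maps that preserve the distance to the base point up to bounded factors. The induced maps commute with the connecting homomorphisms $MDH^\infty_\bullet\to MDH^b_\bullet$.

\begin{question}[\cite{BHPS}; see also \cite{Ng,FP}]\label{question}
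Suppose that, at every point of a subanalytic germ and for every $b$, the identity induces an isomorphism from the inner to the outer MD-homology. Is the germ LNE?
\end{question}

For a closed subanalytic germ $(Z,0)\subset\R^N$ and $c>1$, put
\[
Z^*=Z\setminus\{0\},\qquad N_c(Z)=\{p\ne0:\ \dist(p,Z)<\|p\|^c\}.
\]
We regard these sets as germs at $0$. Their homology is that of their intersection with a small ball. The comparison theorems of \cite[Sections 10 and 11]{BHPS} give, for the outer metric and $1\le b<\infty$,
\begin{equation}\label{eq_horn}
MDH^\infty_\bullet(Z,A)\cong H_\bullet(Z^*,A),\qquad
MDH^b_\bullet(Z,A)\cong\varinjlim_{c\downarrow b}H_\bullet(N_c(Z),A),
\end{equation}
and the connecting homomorphism corresponds to the inclusions $Z^*\subset N_c(Z)$. (The horn neighbourhoods $\bigcup_{q\in Z}B(q,\eta\|q\|^c)$ used there are cofinal with the $N_c(Z)$.)

We call $Z$ \emph{$b$-stable} if $H_\bullet(Z^*,\mathbb Z)\to\varinjlim_{c\downarrow b}H_\bullet(N_c(Z),\mathbb Z)$ is an isomorphism. By universal coefficients, the same then holds for every $A$. We will often use that points at distance $O(\|p\|^c)$ from $Z$ lie in $N_{c'}(Z)$ for every $c'<c$.

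\begin{lem}\label{lem_stable}
Let $Z,Z'$ be closed subanalytic germs and let $b\ge1$.

(1) If $Z$ is a cone, then it is $b$-stable.

(2) Let $\varphi:Z^*\to Z'^*$ be a continuous surjection with $\|\varphi(p)\|\sim\|p\|$ that induces an isomorphism in homology. Suppose that for some $a>b$
\[
\|\varphi(p)-\varphi(q)\|+\|p\|^a\sim\|p-q\|+\|p\|^a .
\]
If $Z'$ is $b$-stable, then so is $Z$.

(3) Suppose there are $\varepsilon,K>0$ such that $Z\cap B(p,\rho)$ is null-homotopic in $Z\cap B(p,K\rho)$ whenever $p\in Z^*$ and $\rho\le\varepsilon\|p\|^b$. Then $Z$ is $b$-stable.
\end{lem}

\begin{proof}
(1) Radial projection maps $N_c(Z)\cap B(0,\rho)$, with intervals as fibres, onto the subset $\{\dist(\cdot,Z)<\rho^{c-1}\}$ of the unit sphere. For small $\rho$ this set deformation retracts onto the link of $Z$.

(2) Take a locally finite partition of unity $\{\psi_i\}$ on $\{\dist(p,Z)<\|p\|/2\}$ and points $q_i\in Z^*$ such that $\|p-q_i\|\le\dist(p,Z)+\|p\|^a$ on the support of $\psi_i$. Put $\Phi=\sum\psi_i\varphi(q_i)$. Define $\Psi$ near $Z'$ in the same way, using preimages under $\varphi$ of the chosen points.

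Let $b<c'<c<a$. If $p\in N_c(Z)$, $q\in Z^*$ and $\|p-q\|\lesssim\|p\|^c$, then $\|\Phi(p)-\varphi(q)\|\lesssim\|p\|^c$. The analogous statement holds for $\Psi$. So $\Phi$ maps $N_c(Z)$ into $N_{c'}(Z')$, and $\Psi$ maps $N_c(Z')$ into $N_{c'}(Z)$. The maps $\Psi\Phi$ and $\Phi\Psi$ move points of $N_c$ by $O(\|p\|^c)$, so they are linearly homotopic to the inclusions $N_c\subset N_{c'}$. Likewise $\Phi|_{Z^*}$ is linearly homotopic to $\varphi$. Thus $\Phi$ induces an isomorphism of the direct limits that is compatible with $\varphi_*$.

(3) This is the usual extension over skeleta. Let $b<c'<c$. Triangulate the open set $N_c(Z)$ so that a simplex containing $p$ has diameter at most $\|p\|^c$. Send each vertex to a nearest point of $Z$. Since $\|p\|^c=o(\|p\|^b)$, the hypothesis allows us to extend this map over the successive skeleta near $0$. We obtain a continuous map $R:N_c(Z)\to Z^*$ with $\|R(p)-p\|\lesssim\|p\|^c$. It is linearly homotopic to the inclusion inside $N_{c'}(Z)$, which gives surjectivity. The same induction on a fine triangulation of $Z^*$, multiplied by $[0,1]$, shows that $R|_{Z^*}$ is homotopic to the identity in $Z^*$. This gives injectivity.
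\end{proof}

From now on
\[
f=xz^2-y^3-x^4,\qquad X=\{f=0\},\qquad T=\{xz^2=y^3\}.
\]
The germ $X$ is Arnold's isolated singularity $Q_{10}$. Its tangent cone $T$ is smooth off the $x$-axis. Both surfaces are invariant under the action $\lambda\cdot(x,y,z)=(\lambda^6x,\lambda^8y,\lambda^9z)$. We compare them by a map that replaces a trefoil knot complement in the link of $X$ by a solid torus. Homology does not see this change.

Put $h=|y|^3/|x|^4$. It equals $|z^2-x^3|/|x|^3$ on $X^*$ and $|z|^2/|x|^3$ on $T^*$. So on both it is a continuous function with values in $[0,\infty]$. On $X^*\cap\{h\ge2\}$ define, with the principal branch of the root,
\[
\zeta=z\Big(1+\frac{x^3}{z^2-x^3}\Big)^{-1/2},\qquad\text{so that}\quad\zeta^2=z^2-x^3 .
\]
The map $\iota(x,y,z)=(x,y,\zeta)$ is a homeomorphism onto $T^*\cap\{h\ge2\}$, with inverse given by $z=\zeta(1+x^3/\zeta^2)^{1/2}$. Here $|z|\sim|\zeta|\gtrsim|x|^{3/2}$. Hence, near $0$, the maps $\iota$ and $\iota^{-1}$ have bounded differentials, and $|\zeta-z|\lesssim|x|^{3/2}$.

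Let $\chi$ be equal to $0$ where $h\le2$, to $h-2$ where $2\le h\le3$, and to $1$ where $h\ge3$. Define
\[
\varphi:X^*\to T^*,\qquad\varphi(x,y,z)=(x,\chi^2y,\chi^3\zeta),
\]
which means $(x,0,0)$ where $h\le2$. This map is continuous and surjective, and $\|\varphi(p)\|\sim\|p\|$ near $0$. It multiplies $h$ by $\chi^6$.

\begin{lem}\label{lem_phi}
The map $\varphi$ induces an isomorphism in integral homology.
\end{lem}

\begin{proof}
By equivariance we may work with the global surfaces. We apply Mayer--Vietoris to $X^*=\{h<3\}\cup\{h>2\}$ and $T^*=\{h<3\}\cup\{h>0\}$. The map $\varphi$ is a homeomorphism between the second sets, and also between the intersections. It preserves $x$, and $x:T^*\cap\{h<3\}\to\C^*$ is a homotopy equivalence. So it suffices to show that $x:X^*\cap\{h<3\}\to\C^*$ is a homology isomorphism.

The action makes this map a fibre bundle. Its fibre $\{z^2=y^3+1,\ |y|^3<3\}$ is a torus minus a disc. Its monodromy is $(y,z)\mapsto(\omega y,-z)$, where $\omega$ is a primitive cube root of unity. The monodromy multiplies $dy/z$ by $-\omega$, so its eigenvalues on $H_1\cong\mathbb Z^2$ are $-\omega$ and $-\bar\omega$. Since $(1+\omega)(1+\bar\omega)=1$, the monodromy minus the identity is invertible over $\mathbb Z$. The Wang sequence gives the result.
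\end{proof}

\begin{lem}\label{lem_out}
The germ $X$ is $b$-stable for every $b\ge1$.
\end{lem}

\begin{proof}
\underline{\it Case 1:} $b<3/2$. Where $h\ge3$ we have $\|\varphi(p)-p\|\lesssim\|p\|^{3/2}$. The parts of $X$ and $T$ where $h\le3$ lie in
\[
D=\{|y|^3\le3|x|^4,\ |z|^2\le4|x|^3\}.
\]
The slices of $D$ with $x$ fixed are convex. Changing only $z$, we see that every point of $D$ is within $O(|x|^{3/2})$ of $X$ and of $T$. So each of $X,T$ lies within $O(\|p\|^{3/2})$ of the other, and the segment $[p,\varphi(p)]$ lies within $O(\|p\|^{3/2})$ of both.

It follows that the systems $N_c(X)$ and $N_c(T)$ are cofinal as $c\downarrow b$, and that the inclusion of $X^*$ is homotopic in them to $\varphi$. Lemmas \ref{lem_stable}(1) and \ref{lem_phi} give the result.

\underline{\it Case 2:} $b\ge3/2$. Let $b<c'<c$. We deform $N_c(X)$ into $X^*$ inside $N_{c'}(X)$, keeping $X^*$ fixed. This implies $b$-stability.

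Put $\delta=\dist(p,X)$. Near $0$ we have $\|D^2f\|\sim\|p\|$, and
\begin{equation}\label{eq_dist}
|f(p)|\sim\delta\,\|df(p)\|+\delta^2\|p\|.
\end{equation}
The upper bound on $|f|$ is Taylor's formula. For the lower bound, restrict $f$ to the complex lines through $p$. A polynomial $P$ of degree at most $4$ with no root of modulus less than $\delta$ satisfies $\delta|P'(0)|+\delta^2|P''(0)|\lesssim|P(0)|$.

Set
\[
\Lambda=|x|^4+|y|^3+\|p\||z|^2,\qquad (u_1,u_2,u_3)=\big(\Lambda/\|p\|^2,\ \Lambda^{1/3},\ (\Lambda/\|p\|)^{1/2}\big).
\]
Then $\|p\|^4\lesssim\Lambda\lesssim\|p\|^3$, $u_i\lesssim\|p\|$, $|y|\le u_2$ and $|z|\le u_3$. Also
\[
\|df\|\lesssim|x|^3+|y|^2+\|p\||z|\lesssim\Lambda\|p\|^{-3/2}.
\]
With $\Theta=\|df\|+\|p\|^{c+1}$, the estimate \eqref{eq_dist} gives
\begin{equation}\label{eq_small}
|f|\lesssim\|p\|^c\,\Theta\lesssim\|p\|^{c-3/2}\Lambda\qquad\text{on }N_c(X).
\end{equation}

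We claim that $\sum u_i|\partial_if|\gtrsim\Lambda$ on $\Omega=\{|f|<\varepsilon\Lambda\}$ for small $\varepsilon$. If $|y|,|z|\le|x|$, the sum is at least $|y|^3+|x||z|^2$, while $\Lambda\lesssim|y|^3+|x||z|^2+|f|$. Otherwise $\Lambda\sim\|p\|^3$, $u_i\sim\|p\|$ and $\|df\|\sim\|p\|^2$. This proves the claim.

On $\Omega$ consider the locally Lipschitz vector field $\xi$ with components
\[
\xi_i=\frac{u_i^2\,\overline{\partial_if}}{\sum_ju_j^2|\partial_jf|^2}.
\]
It satisfies $df(\xi)=1$ and $|\xi_i|\lesssim u_i/\Lambda$. Hence $\|\xi\|\lesssim\|p\|/\Lambda$, and the derivative of $\Lambda$ along $e^{i\theta}\xi$ is bounded for all real $\theta$. Moreover,
\begin{equation}\label{eq_hess}
\|D^2f\cdot\xi\|\lesssim\|p\|(|\xi_1|+|\xi_3|)+|y||\xi_2|\lesssim\|p\|^{-1}+\|p\|^{1/2}\Lambda^{-1/2}+\Lambda^{-1/3}\lesssim\|p\|^{-3/2}.
\end{equation}

For $p\in N_c(X)$ solve $\dot p_s=-f(p)\,\xi(p_s)$ with $p_0=p$. Then $f(p_s)=(1-s)f(p)$. By \eqref{eq_small}, $|f(p)|=o(\Lambda(p))$. So $\Lambda$ and the norm change by a factor $1+o(1)$ along the solution, which therefore stays in $\Omega$ and exists for $0\le s\le1$. By \eqref{eq_small} and \eqref{eq_hess},
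\[
\|df(p_s)-df(p)\|\lesssim\|p\|^{c-3/2}\Theta(p),
\]
so $\Theta(p_s)\sim\Theta(p)$. Thus $|f(p_s)|\lesssim\|p_s\|^c\Theta(p_s)$, and \eqref{eq_dist} gives $\dist(p_s,X)\lesssim\|p_s\|^c$. The map $(p,s)\mapsto p_s$ is the required deformation.
\end{proof}

By \cite{BMo}, there is a closed semialgebraic LNE germ $\widetilde X$ with a semialgebraic inner bi-Lipschitz homeomorphism $X\to\widetilde X$. Since $d_X(p,0)\sim\|p\|$, this map preserves norms up to bounded factors. So the inner MD-homology of $X$ is the outer MD-homology of $\widetilde X$. Applying \cite{BMo} to the link of $T$ and taking the cone gives a similar model $\widetilde T$ of $T$ that is a cone. It is LNE by \cite[Proposition 2.8]{KPR}.

\begin{lem}\label{lem_inn}
The germ $\widetilde X$ is $b$-stable for every $b\ge1$.
\end{lem}

\begin{proof}
\underline{\it Case 1:} $b<4/3$. By Lemma \ref{lem_stable}(1), (2) and Lemma \ref{lem_phi}, it suffices to prove that
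\begin{equation}\label{eq_qi}
d_T(\varphi(p),\varphi(q))+\|p\|^{4/3}\sim d_X(p,q)+\|p\|^{4/3}.
\end{equation}
Call $\{h\le3\}\cup\{0\}$ the \emph{core} of $X$ or of $T$, and put $\varphi(0)=0$. For $p',q'$ in either core,
\begin{equation}\label{eq_core}
d_{inn}(p',q')\lesssim|x(p')-x(q')|+|x(p')|^{4/3}.
\end{equation}
Indeed, along an orbit in the core we have $|dy|+|dz|\lesssim|dx|$. So we can move $q'$ into the slice $\{x=x(p')\}$ along a path of length $O(|x(p')-x(q')|)$. That slice of the core is obtained from the compact connected slice $\{x=1\}$ by multiplying $y$ and $z$ by numbers of modulus at most $|x(p')|^{4/3}$. This proves \eqref{eq_core}.

Take a path of length $l\le1$ from $p$ to $q$ in $X$. Outside the core, $\varphi=\iota$ changes lengths by bounded factors. If the path meets the core, let $p'$ and $q'$ be its first and last points there. Then $|x(p')-x(q')|\le l$ and $\|p'\|\le\|p\|+l$. Applying \eqref{eq_core} to $\varphi(p')$ and $\varphi(q')$, we get $d_T(\varphi(p),\varphi(q))\lesssim l+\|p\|^{4/3}$. The opposite inequality is proved in the same way: use $\iota^{-1}$ to lift the parts of a path in $T$ before and after its visits to the core. This gives \eqref{eq_qi}.

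\underline{\it Case 2:} $b\ge4/3$. By Lemma \ref{lem_stable}(3), it suffices to show that an inner ball of $X$ with centre $p$ and radius $\rho\le\varepsilon\|p\|^{4/3}$ is null-homotopic in the concentric inner ball of radius $K\rho$.

The surfaces $s^{-1}X=\{xz^2-y^3=sx^4\}$ converge smoothly to $T$ off the $x$-axis as $s\to0$. So the assertion holds, even for $\rho\le\varepsilon\|p\|$, when $p$ lies outside the cone $\{|y|,|z|\le|x|\}$.

Let $p$ lie in this cone, and put $x_0=x(p)$. The map $q\mapsto(x_0/x(q))^{1/6}\cdot q$ fixes $p$ and has bounded differential on the ball. It is homotopic to the identity along orbits, with tracks of length $O(\rho)$. It sends the ball into an intrinsic ball of radius $O(\rho)$ of the curve
\[
\Sigma=X\cap\{x=x_0\}=\{x_0z^2=y^3+x_0^4\}.
\]
A smooth closed complex curve in $\C^2$ is complete and has non-positive curvature. So the injectivity radius of $\Sigma$ is at least half the infimum of the lengths of its non-contractible loops. The projection $y:\Sigma\to\C$ is a double cover with three branch points, at mutual distance $\sqrt3|x_0|^{4/3}$. A loop of length less than $|x_0|^{4/3}$ projects into a disc containing at most one of them. The preimage of such a disc is a disjoint union of discs, so the loop is contractible. Hence, for small $\varepsilon$, the intrinsic ball above is a disc. This proves the assertion.
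\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_MD}]
For $\gamma(t)=(t^6,-t^8,0)$ we have $f(\gamma(t)+t^8w)=t^{22}w_3^2+O(t^{24})$. The initial polynomial $w_3^2$ is not squarefree, so $X$ is not LNE by Theorem \ref{thm_main}. (This also follows from \cite{FS} or \cite{MP}.)

At points other than $0$ the surface is smooth, and there is nothing to prove. At $0$, the inner and outer chain complexes coincide for $b=\infty$. They also coincide for $b<1$, because then any two simplices of the same dimension are $b$-equivalent for both metrics. For $1\le b<\infty$ consider
\[
MDH^\infty_\bullet((X,0),A)\longrightarrow MDH^b_\bullet((X,0,d_{inn}),A)\longrightarrow MDH^b_\bullet((X,0,d_{out}),A).
\]
By \eqref{eq_horn} and Lemma \ref{lem_inn}, the first map is an isomorphism. By \eqref{eq_horn} and Lemma \ref{lem_out}, so is the composite. Hence the second map is an isomorphism.
\end{proof}

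\begin{rem}
The example answers Question \ref{question} because a knot complement has the homology of a circle. It does not answer the related question in \cite{BHP}, whether the inner and outer MD fundamental groups detect the LNE property of normal surface singularities.
\end{rem}

\end{document}
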